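\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\bf R}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\begin{document}
\title{Optimal Regularity of Absolute Minimizers\\ in Normed Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em Abstract.} We find the optimal modulus of continuity for the gradient of absolutely minimizing Lipschitz functions on every normed plane with strictly convex dual ball. The best H\"older exponent is often smaller than Aronsson's $1/3$, even for smooth norms.

\section{Introduction}

Let $\|\cdot\|$ be a norm on $\R^2$, let $H$ be the dual norm, and put $K=\{H\le1\}$. This paper concerns the Aronsson equation
$$\sum_{i,j}H_i(Du)H_j(Du)\,u_{ij}=0,\leqno(1)$$
which governs the best Lipschitz extensions with respect to $\|\cdot\|$. Its solutions are understood as {\em absolute minimizers} (Section 2), a notion which requires no smoothness of $H$. For the Euclidean norm, (1) is the infinity Laplace equation [A1].

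The Dirichlet problem is uniquely solvable for every norm [J], [ACJ], and the basic question is the regularity of the solution. In the Euclidean plane, Aronsson's solution $|x_1|^{4/3}-|x_2|^{4/3}$ shows that one cannot go beyond $C^{1,1/3}$ [A2]. Solutions are $C^1$ by Savin [S] and $C^{1,\alpha}$ by Evans and Savin [ES]. The exponent $1/3$ was recently reached by Xu [X]; see also [Br] for a hodograph approach. In higher dimensions a $C^{1,\alpha}$ estimate with a non-explicit $\alpha$ is given in [O].

For other norms less was known. Wang and Yu [WY] extended Savin's theorem to $C^2$ uniformly convex Hamiltonians. By Fa, Wang and Zhou [FWZ], all planar absolute minimizers are $C^1$ if and only if $K$ is strictly convex. As far as we know, the optimal regularity had not been found for any non-Euclidean norm.

We determine it for every strictly convex $K$. Let $h(\theta)$ be the support function of $K$, and let $0=k_0<k_1\le k_2\le\ldots$ be the eigenvalues of Hilbert's operator
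$$-(h^2f')'=k\,h(h''+h)f,\qquad f(\theta+\pi)=f(\theta),\leqno(2)$$
known from the Brunn--Minkowski theory [KM]. For an arc $I\subset\partial K$ of length $|I|$, at most half of the perimeter, put
$$V(I)=\min_{c\in\R}\int_I(\theta-c)^2\,d\sigma ,$$
where $\theta$ is the angle of the normal and $\sigma$ is the arc length. We prove that

\smallskip
$(i)$ an interior $C^{1,\alpha}$ estimate holds if and only if $k_2\le1+1/\alpha$ and $V(I)\ge c|I|^{1/\alpha}$ for some $c>0$ and all $I$;

\smallskip
$(ii)$ if $\partial K$ is $C^2$ with positive curvature, the best exponent is $\alpha=1/\max(3,k_2-1)$;

\smallskip
$(iii)$ for the $\ell^q$ norm, $1<q<\infty$, it is $\alpha=1/(2\max(q,q')-1)$, where $q'=q/(q-1)$.

\smallskip
The exponent in $(ii)$ can be arbitrarily small, and it is less than $1/3$ for some norms arbitrarily $C^\infty$-close to the Euclidean one. These statements follow from Theorem 4.1, which gives the exact modulus of continuity, H\"older or not. For the Euclidean norm we recover the exponent of [X] by a different proof.

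The Legendre transform makes (1) linear, and the eigenfunctions of $k_1,k_2$ give a two-dimensional space of solutions $w$ of the linear equation. For a solution $v$ of a regularized equation, the map $x\mapsto x-Dw(Dv(x))$ is quasiregular. If $w$ is small, this map is injective by the argument principle, and its injectivity is the required estimate. The quasiregularity of gradients and the separation of variables in the hodograph plane come from the theory of the $p$-Laplacian [BI], [IM]. Comparison with an explicit solution by counting points of tangency is classical for minimal surfaces [FO]. Our extremal solutions are Legendre transforms of functions whose gradient map is injective but degenerate, like the singular special Lagrangian potentials of [NV].

Our method is two-dimensional. We expect, however, that the answer $(iii)$ is not:

\medskip
{\bf Conjecture.} {\em For the $\ell^q$ norm the exponent in $(iii)$ is the optimal one in every dimension.}

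\medskip
For $q=2$ this is the well-known $C^{1,1/3}$ conjecture.

\section{Aronsson--Crandall--Juutinen Theory}

From now on $K$ is strictly convex. Unless stated otherwise, positive constants $c,C$ depend only on the norm, and $a\asymp b$ means $cb\le a\le Cb$. The discs $B_r$ are Euclidean.

Put $\nu=(\cos\theta,\sin\theta)$ and $\tau=\nu^\perp$, where $\perp$ is the rotation by $\pi/2$. The function $h(\theta)=\|\nu(\theta)\|$ is $C^1$, and
$$\gamma(\theta)=h\nu+h'\tau$$
is the point of $\partial K$ with outer normal $\nu$. The distribution $S=h''+h$ is a non-negative measure without atoms, and $d\gamma=\tau\,dS$. It vanishes on the intervals of $\theta$ which correspond to corners of $K$.

A function $u\in C(\Omega)$ is an {\em absolute minimizer} if its Lipschitz constants on $\overline G$ and on $\partial G$, with respect to $\|\cdot\|$, coincide for every open $G\Subset\Omega$. We use the following results of [ACJ]; see also [AS] for the uniqueness.

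\medskip
{\bf THEOREM (Comparison with Cones).} {\em A function $u\in C(\Omega)$ is an absolute minimizer if and only if, for every open $G\Subset\Omega$, $z\notin G$ and $b\in\R$, the function $u-b\|x-z\|$ attains its maximum and its minimum over $\overline G$ on $\partial G$. Absolute minimizers are locally Lipschitz. Two absolute minimizers in a bounded domain which are continuous up to the boundary and agree on it are equal.}

\medskip
We regularize the norm and the equation simultaneously. Let $h_n$ be the sum of $1/n$ and a mollification of $h$ at scale $1/n$. Then $h_n\to h$ in $C^1$ and $h_n''+h_n>0$. So $h_n$ is the support function of a smooth symmetric body $K_n$ with positive curvature. Denote the corresponding objects by $\|\cdot\|_n$, $H_n$, $\gamma_n$, $S_n$. For $p=p_n=n+3$ consider the equation
$$\operatorname{div}DF_n(Dv)=0,\qquad F_n=H_n^{p}/p.\leqno(3_n)$$
The eigenvalues of $D^2F_n(P)$ are comparable to $|P|^{p-2}$, with constants depending on $n$. Thus the standard theory applies [T], [G, Ch.~8]. Weak solutions are the local minimizers of $\int F_n(Dv)$. They obey the comparison principle, they are $C^1$, and $|Dv|^{(p-2)/2}Dv\in W^{1,2}_{\rm loc}$. Outside $Z=\{Dv=0\}$ they are smooth and satisfy
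$$\tr(a\,D^2v)=0,\qquad a=D^2F_n(Dv).\leqno(4)$$
By (4) the map $|Dv|^{(p-2)/2}Dv$ reverses orientation and has bounded distortion outside $Z$. Its derivative vanishes a.e.\ on $Z$. Hence, as in [BI], it is quasiregular up to a reflection, and {\em $Z$ is discrete unless $v$ is constant.}

\medskip
{\bf Proposition 2.1.} {\em $1).$ A locally uniform limit of solutions $v_n$ of $(3_n)$ is an absolute minimizer.

$2).$ Let $u$ be an absolute minimizer near a closed disc $\overline B$. Then the solutions $u_n$ of $(3_n)$ in $B$ with $u_n=u$ on $\partial B$ converge uniformly to $u$.}

\medskip
{\em Proof.} 1). The function $b\|x-z\|_n^{(p-2)/(p-1)}$ solves $(3_n)$ for $x\ne z$, since its flux is a constant multiple of $(x-z)/\|x-z\|_n^2$. Apply the comparison principle and let $n\to\infty$. The limit enjoys comparison with cones.

2). Since $\int_BF_n(Du_n)\le\int_BF_n(Du)$, the sequence $u_n$ is bounded in $W^{1,4}(B)$, hence precompact in $C(\overline B)$. Every limit equals $u$ by 1) and uniqueness. \hfill$\square$

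\section{Some properties of Hilbert's operator}

The eigenvalues $k_j$ of (2) are the min-max values of the quotient
$$\int_0^\pi h^2f'^2\,d\theta\Big/\int_0^\pi f^2h\,dS$$
on $\pi$-periodic $H^1$ functions. Since $S$ has no atoms, the eigenfunctions are $C^1$. Let $f_0={\rm const},f_1,f_2$ be orthonormal in $L^2(h\,dS)$, with eigenvalues $k_0,k_1,k_2$. Put
$$y_j=hf_j,\qquad\mu_j=k_j-1,\qquad dm=dS/h .$$
Then (2) takes the form
$$dy_j'+y_j\,d\theta=-\mu_jy_j\,dm .\leqno(5)$$
By Gronwall's inequality, a nonzero solution of such an equation has only simple zeros.

\medskip
{\bf Lemma 3.1.} {\em One has $0<\mu_1\le\mu_2$ and $k_2<k_3$. The Wronskian $W=y_1y_2'-y_1'y_2$ never vanishes. Every nontrivial linear combination of $y_1,y_2$ has exactly two zeros in $[0,\pi)$, both simple.}

\medskip
{\em Proof.} Let $j=1$ or $2$. Being orthogonal to the constants, $f_j$ has a positive even number of zeros per period. A nodal interval $J$ is thus shorter than $\pi$, and by Wirtinger's inequality
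$$\mu_j\int_Jy_j^2\,dm=\int_J(y_j'^2-y_j^2)\,d\theta>0 .$$
So $\mu_j>0$ and $m(J)>0$. Suppose there are at least four nodal intervals. Then some nontrivial combination of the restrictions of $f_j$ to three of them is orthogonal to $f_0,\ldots,f_{j-1}$. Its quotient equals $k_j$, so it is an eigenfunction. This is impossible, as it vanishes on an interval. Hence $y_j$ has exactly two zeros per period.

By (5), $dW=(\mu_1-\mu_2)y_1y_2\,dm$. If $\mu_1=\mu_2$, then $W$ is a nonzero constant. Let $\mu_1<\mu_2$. If $y_1>0$ and $y_2\ge0$ on a nodal interval $(s,t)$ of $y_1$, then
$$0>W(t)-W(s)=-y_1'(t)y_2(t)+y_1'(s)y_2(s)\ge0,$$
which is absurd. The other sign combinations are the same. So $y_2$ changes sign inside both nodal intervals of $y_1$, and the zeros interlace strictly. Therefore $W$ has one and the same sign at these four zeros. It is monotone between them, so it never vanishes.

Thus the vector $(y_1,y_2)$ rotates strictly monotonically and makes one turn per period, which gives the last assertion. Finally, eigenspaces have dimension at most two. If $k_1<k_2=k_3$, we could choose $y_2$ sharing a zero with $y_1$, contrary to $W\ne0$. Hence $k_2<k_3$. \hfill$\square$

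\medskip
Define vector fields $X_1,X_2$ on $\R^2$ by
$$X_j(s\gamma(\theta))=s^{\mu_j}(y_j\tau-y_j'\nu),\qquad s\ge0 .$$
By (5), $d(y_j\tau-y_j'\nu)=\mu_jy_j\nu\,dm$. Hence this expression is constant wherever $\gamma$ is, and $X_j$ is well defined and continuous. Let $X$ be the matrix with columns $X_1,X_2$, and let $\Lambda={\rm diag}(\mu_1,\mu_2)$. Then $\det X(\gamma(\theta))=W(\theta)\neq0$, and
$$X(sP)=X(P)s^\Lambda,\qquad dX=\Big(\nu\tau^T\,dm+\Id\,\frac{ds}{s}\Big)X\Lambda .\leqno(6)$$
The modulus of continuity will be expressed through
$$\rho(P,Q)=\min_{\lambda\in\R^2,\ |\lambda|=1}\big|X(P)\lambda-X(Q)\lambda\big| .$$
By Lemma 3.1, the set of fields $X\lambda$ with $|\lambda|=1$, and hence $\rho$, does not depend on the choice of $f_1,f_2$. By (6),
$$\rho(sP,sQ)\ge\min(s^{\mu_1},s^{\mu_2})\,\rho(P,Q).\leqno(7)$$

\medskip
{\bf Lemma 3.2.} {\em The eigenvalues $k_{1,n},k_{2,n}$ of $K_n$ tend to $k_1,k_2$. Along a subsequence the corresponding normalized eigenfunctions converge in $C^1$ to an admissible choice of $f_1,f_2$.}

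\medskip
{\em Proof.} Testing with $f_0,f_1,f_2$ gives $\limsup k_{j,n}\le k_j$. So the normalized eigenfunctions $f_{j,n}$ are bounded in $H^1$. The increment of $h_n^2f_{j,n}'$ on an interval $J$ is at most $CS_n(J)$. Since $S_n\to S$ weakly and $S$ has no atoms, the $f_{j,n}$ are precompact in $C^1$. Their limits are orthonormal eigenfunctions for $K$, orthogonal to the constants, with eigenvalues at most $k_1$ and $k_2$ respectively. These eigenvalues must equal $k_1$ and $k_2$. \hfill$\square$

\medskip
We pass to this subsequence and fix this choice. The next proposition computes $\rho$ near the diagonal; it is the technical core of the section.

\medskip
{\bf Proposition 3.1.} {\em $1).$ Let $P,Q_0$ be the ends of an arc $I\subset\partial K$, and let $Q=e^{-\eta}Q_0$ with $\eta\ge0$. If $|I|+\eta>0$ is small enough, then
$$\rho(P,Q)\asymp\frac{|I|\,V(I)+\eta^2}{|I|+\eta}.$$

$2).$ For every $\lambda\ne0$ the map $P\mapsto X(P)\lambda$ is a homeomorphism of $\R^2$. In particular, $\rho(P,Q)>0$ for $P\ne Q$.}

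\medskip
{\em Proof.} 1). Write $I=\gamma(J)$ for an interval $J$. Since $\gamma(\theta+\pi)=-\gamma(\theta)$, for short arcs the length of $J$ stays below a constant smaller than $\pi$. Rotate the axes so that $0\in J$ and $\int_J\theta\,dm=0$. Put
$$M_0=m(J),\quad M_2=\int_J\theta^2dm,\quad\delta=M_0+\eta,\quad R=(M_0M_2+\eta^2)^{1/2}.$$
Then $M_0\asymp|I|$ and $M_2\asymp V(I)$. Also $M_2\le CM_0$, $R\le C\delta$ and $\int_J|\sin\theta|\,dm\le R$.

Let $X_*=X(\gamma(0))$. For $\theta\in J$ and $e^{-\eta}\le s\le1$ define a matrix $E$ by $X(s\gamma(\theta))=(\Id+E)X_*$. Integrating (6) from $\gamma(0)$ gives $|E|\le C\delta$. The second component of $\nu$ is $\sin\theta$, so the second row obeys the better bound $|E_{21}|+|E_{22}|\le CR$.

Now integrate (6) from $Q$ to $Q_0$ along the ray, and then along $I$. We get $X(P)-X(Q)=(A+B)X_*\Lambda$, where
$$A=\pm\int_J\nu\tau^Tdm+\eta\,\Id,\qquad B=\pm\int_J\nu\tau^TE\,dm+\int_{e^{-\eta}}^1E\,\frac{ds}s .$$
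Since $\tau=(-\sin\theta,\cos\theta)$, the two entries of $\tau^TE$ are $O(\delta|\sin\theta|+R)$ and $O(\delta)$. Hence
$$A=\begin{pmatrix}O(R)&O(M_0)\\O(M_2)&O(R)\end{pmatrix},\qquad
B=\begin{pmatrix}O(\delta R)&O(\delta^2)\\O(\delta M_2+R^2)&O(\delta R)\end{pmatrix}.$$
Using $\delta^2M_2\le2(M_0^2+\eta^2)M_2\le C\delta R^2$, we obtain $\det(A+B)=\det A+O(\delta R^2)$. The matrix $\int_J\nu\tau^Tdm$ is traceless. It differs by a rotation from the non-negative matrix $\int_J\nu\nu^Tdm$, whose trace is $M_0$. Therefore $|A|\asymp\delta$ and
$$\det A=\eta^2+\frac12\int_J\!\int_J\sin^2(\theta-\tilde\theta)\,dm(\theta)\,dm(\tilde\theta)\asymp R^2 .$$
Since $|B|\le C\delta^2$, the least singular value of $A+B$ is comparable to $R^2/\delta$ for small $\delta$. The matrices $X_*\Lambda$ and their inverses are uniformly bounded, and 1) follows.

2). By strict convexity, $V(I)>0$ when $|I|>0$. So 1) and (7) show that $X\lambda$ is locally injective outside the origin. By (6) it maps $\R^2\setminus\{0\}$ properly to itself. It is therefore a covering. On $\partial K$ we have $X\lambda=-y'\nu+y\tau$, with $y=\lambda_1y_1+\lambda_2y_2$. This $y$ has four simple zeros in $[0,2\pi)$, so the vector $(-y',y)$ makes two clockwise turns. The frame $(\nu,\tau)$ makes one counterclockwise turn. The winding number is $-1$, and the covering has one sheet. \hfill$\square$

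\section{Legendre Transform and the Argument Principle}

If $v$ solves (4) and $D^2v$ is invertible, its local Legendre transform $w(P)=P\cdot x-v(x)$, $P=Dv(x)$, satisfies $D^2w=(D^2v)^{-1}$. In two dimensions this gives the linear equation
$$\tr\big(a^{-1}D^2w\big)=0,\qquad a=D^2F_n(P).\leqno(8_n)$$
Conversely, a solution of $(8_n)$ with invertible Hessian transforms into a solution of (4).

\medskip
{\bf Lemma 4.1.} {\em There are homogeneous solutions $w_{1,n},w_{2,n}\in C^1(\R^2)\cap C^\infty(\R^2\setminus\{0\})$ of $(8_n)$, of degrees $\kappa_{j,n}>1$ tending to $k_j$, such that the matrix $X^n=(Dw_{1,n},Dw_{2,n})$ tends to $X$ locally uniformly.}

\medskip
{\em Proof.} We drop the indices $j,n$ and put $r=h''+h$. On $\partial K$ one has $DH=\nu/h$. Differentiating in $\theta$ gives $r\,D^2H\tau=\gamma^\perp/h^2$, and also $D^2H\gamma=0$. So $D^2H=\gamma^\perp\otimes\gamma^\perp/(rh^3)$, and the cofactor matrix of $a=D^2F(\gamma)$ equals
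$$\frac{p-1}{h^2}\,\tau\otimes\tau+\frac1{rh^3}\,\gamma\otimes\gamma .$$
Put $g=-h^2f'/k$, so that $g'=rhf$ by (2). Define $w(s\gamma(\theta))=s^\kappa g(\theta)$. Then
$$Dw(s\gamma)=s^{\kappa-1}\Big(f\gamma^\perp+\frac{\kappa g}{h}\,\nu\Big).$$
Differentiating in $\theta$ at $s=1$, we find
$$r\,D^2w\,\tau=(\kappa-1)rf\nu+(\kappa-k)\frac{g}{h^2}\,\gamma^\perp .$$
Thus $D^2w(\tau,\tau)=(\kappa-k)g/(rh)$, while $D^2w(\gamma,\gamma)=\kappa(\kappa-1)g$. Equation $(8_n)$ reduces to
$$(p-1)(\kappa-k)+\kappa(\kappa-1)=0 .$$
This has a root $\kappa\in(1,k)$, and $k-\kappa=O(1/p)$. For $\kappa=k$ the bracket in the formula for $Dw$ equals $y\tau-y'\nu$, with $y=hf$. The convergence now follows from Lemma 3.2 and the uniform convergence $\gamma_n\to\gamma$. \hfill$\square$

\medskip
Let $\rho_n$ be defined as $\rho$, with $X^n$ in place of $X$. Then $\rho_n\to\rho$ locally uniformly.

\medskip
{\bf Proposition 4.1.} {\em Let $v$ solve $(3_n)$ in $B_r$, with $|Dv|\le L$. Let $M$ be the maximum of the operator norm of $X^n(P)$ for $|P|\le L$. Then
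$$\rho_n(Dv(x),Dv(\tilde x))\le8M|x-\tilde x|/r,\qquad x,\tilde x\in B_{r/2}.$$}

{\em Proof.} Suppose that the inequality fails at $x_0,x_1$. Then $x_0\ne x_1$, $v$ is not constant, and the linear system
$$\big(X^n(Dv(x_0))-X^n(Dv(x_1))\big)\lambda=x_0-x_1$$
has a solution with $|\lambda|<r/(8M)$. Put $w=\lambda_1w_{1,n}+\lambda_2w_{2,n}$ and
$$\Phi(x)=x-Dw(Dv(x)).$$
The map $\Phi$ is continuous, $\Phi(x_0)=\Phi(x_1)$, and $|\Phi(x)-x|<r/8$. Outside the discrete set $Z$ it is smooth, and with $a=D^2F_n(Dv)$ we have
$$a^{-1/2}D\Phi\,a^{1/2}=\Id-\big(a^{-1/2}D^2w\,a^{-1/2}\big)\big(a^{1/2}D^2v\,a^{1/2}\big).$$
By (4) and $(8_n)$ both factors on the right are symmetric and traceless. The product of two such $2\times2$ matrices is the matrix of multiplication by a complex number, and so the whole right side is of this form. Hence $|D\Phi|^2\le C_n\det D\Phi$ outside $Z$.

By Sto\"\i low factorization [AIM, Ch.~5], $\Phi=\Psi\circ\chi$, where $\chi$ is an orientation-preserving quasiconformal homeomorphism and $\Psi$ is holomorphic outside $\chi(Z)$. Being continuous, $\Psi$ is holomorphic everywhere, and it is not constant. So each preimage of $z=\Phi(x_0)$ contributes at least $1$ to the degree $\deg(\Phi,B_{3r/4},z)$, which is therefore at least $2$. But on $\partial B_{3r/4}$ we have $|\Phi(x)-x|<r/8<|x-z|$, so this degree equals $1$. This is a contradiction. \hfill$\square$

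\medskip
The constant $C_n$ does not enter the estimate. This gives, first of all, a uniform gradient bound.

\medskip
{\bf Lemma 4.2.} {\em For all large $n$, every solution $v$ of $(3_n)$ in $B_r$ satisfies $r|Dv(0)|\le C\osc_{B_r}v$.}

\medskip
{\em Proof.} By Proposition 3.1, for large $n$ we have $\rho_n(P,Q)\ge c$ whenever $|P|,|Q|\le1$ and $|P-Q|\ge1/4$. So Proposition 4.1 gives a number $t\in(0,1/2)$, independent of $n$, with the following property. If the gradient of a solution is bounded by $1$ in a disc of radius $b$, then in the concentric disc of radius $tb$ it differs from its value at the center by at most $1/4$.

Fix $r'<r$, and let $x_1$ maximize $(r'-|x|)|Dv(x)|$ on $\overline B_{r'}$. We may assume that the maximum is positive. Put $b=(r'-|x_1|)/2$ and $N=|Dv(x_1)|$. Then $|Dv|\le2N$ in $B_b(x_1)$. Applying the above property to $v/(2N)$ gives $|Dv-Dv(x_1)|\le N/2$ in $B_{tb}(x_1)$. Hence $\osc v\ge tbN\ge tr'|Dv(0)|/2$. Let $r'\to r$. \hfill$\square$

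\medskip
We are ready for the main theorems.

\medskip
{\bf Theorem 4.1.} {\em Let $K$ be strictly convex.

\smallskip
$(i)$ Every absolute minimizer $u$ in $B_2$ with $\osc u\le1$ is $C^1$, and for $x,\tilde x\in B_{1/2}$
$$|Du(x)|\le C,\qquad\rho(Du(x),Du(\tilde x))\le C|x-\tilde x| .$$

$(ii)$ For every $\lambda\ne0$ the inverse of $P\mapsto X(P)\lambda$ is the gradient of an absolute minimizer $U_\lambda$ on $\R^2$. Hence $(i)$ is optimal: for any $P,Q$ there are a unit vector $\lambda$ and points $x,\tilde x$ with $DU_\lambda(x)=P$, $DU_\lambda(\tilde x)=Q$ and $|x-\tilde x|=\rho(P,Q)$.}

\medskip
{\em Proof.} $(i)$. Let $u_n$ solve $(3_n)$ in $B_{3/2}$ with boundary values $u$. Then $\osc u_n\le1$, and $u_n\to u$ uniformly by Proposition 2.1. By Lemma 4.2, $|Du_n|\le C$ in $B_1$ for large $n$. Proposition 4.1 and Lemma 4.1 give
$$\rho(Du_n(x),Du_n(\tilde x))\le C|x-\tilde x|+o(1)$$
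uniformly for $x,\tilde x\in\overline B_{1/2}$. Since $\rho$ is continuous and positive off the diagonal, the continuous maps $Du_n$ form an equicontinuous family on $\overline B_{1/2}$. So they converge uniformly to $Du$, and the estimate passes to the limit. By translation and scaling, $u\in C^1(B_2)$.

$(ii)$. Put $w_n=\lambda_1w_{1,n}+\lambda_2w_{2,n}$ and $\Lambda_n={\rm diag}(\kappa_{1,n}-1,\kappa_{2,n}-1)$. For large $n$ the matrix $X^n$ is invertible on $\partial K$, and hence, by homogeneity, on $\R^2\setminus\{0\}$. There $D^2w_n(P)P=X^n(P)\Lambda_n\lambda\ne0$, so $(8_n)$ forces $\det D^2w_n<0$. Thus $Dw_n=X^n\lambda$ is a proper local diffeomorphism of $\R^2\setminus\{0\}$. For large $n$ its winding number along $\partial K$ is that of $X\lambda$, namely $-1$. So $Dw_n$ is a homeomorphism of $\R^2$.

The Legendre transform $U^n$ of $w_n$ is $C^1$, with $U^n(0)=0$ and $DU^n=(X^n\lambda)^{-1}$. It solves $(3_n)$ classically outside the origin. Its flux is locally bounded, so it is a weak solution on $\R^2$. The homeomorphisms $X^n\lambda$ converge locally uniformly to the homeomorphism $X\lambda$, and therefore their inverses converge locally uniformly to $(X\lambda)^{-1}$. Hence $U^n$ converges in $C^1_{\rm loc}$ to a function $U_\lambda$ with the required gradient. It is an absolute minimizer by Proposition 2.1. \hfill$\square$

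\medskip
{\bf Theorem 4.2.} {\em Let $K$ be strictly convex and $0<\alpha<1$. The estimate
$$[Du]_{C^{0,\alpha}(B_{1/2})}\le C\osc_{B_2}u\leqno(9)$$
holds for all absolute minimizers in $B_2$ if and only if
$$k_2\le1+1/\alpha\qquad\hbox{and}\qquad\inf_I V(I)|I|^{-1/\alpha}>0.\leqno(10)$$
In particular it holds

\smallskip
$(i)$ with $\alpha=1/\max(3,k_2-1)$, if $\partial K$ is $C^2$ with positive curvature;

\smallskip
$(ii)$ with $\alpha=1/(2\max(q,q')-1)$, for the $\ell^q$ norm, $1<q<\infty$.

\smallskip
\noindent In both cases some $U_\lambda$ belongs to no $C^{1,\beta}_{\rm loc}$ with $\beta>\alpha$.}

\medskip
{\em Proof.} We first note that (9) is equivalent to
$$\rho(P,Q)\ge c|P-Q|^{1/\alpha},\qquad P,Q\in K.\leqno(11)$$
Indeed, by (7) inequality (11) extends to any bounded set, and then (9) follows from Theorem 4.1$(i)$. Conversely, the functions $U_\lambda$, $|\lambda|=1$, have uniformly bounded gradients on any fixed disc, by (6). Applying (9) to them on a large disc gives (11).

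Assume (11). For $P\in\partial K$ we have $\rho(sP,0)\le s^{\mu_2}|X_2(P)|$, so $\mu_2\le1/\alpha$. Proposition 3.1 with $\eta=0$ gives the bound on $V(I)$ for short arcs, and hence for all arcs. So (10) holds.

Assume (10), and let $P\in\partial K$, $Q\in K$. If $Q$ is close to $P$, then $|P-Q|\asymp|I|+\eta$ in the notation of Proposition 3.1. That proposition gives $\rho\ge c\eta$ when $\eta\ge|I|$, and $\rho\ge cV(I)$ when $\eta\le|I|$. Either way (11) holds. For the remaining $Q$ it holds by compactness. The general case, $0<H(P)=s\le1$ and $H(Q)\le s$, follows from (7), since $s^{\mu_2}\ge s^{1/\alpha}$.

\smallskip
$(i)$. Here $V(I)\asymp|I|^3$, so (10) reads $1/\alpha\ge\max(3,\mu_2)$. The function $U_{(0,1)}$ has $|DU_{(0,1)}(x)|\asymp|x|^{1/\mu_2}$, so it is no better than $C^{1,1/\mu_2}$.

It remains to find a solution no better than $C^{1,1/3}$. Fix $\theta_0$ and choose $\lambda\ne0$ so that $y=\lambda_1\mu_1y_1+\lambda_2\mu_2y_2$ vanishes at $\theta_0$. Along $\partial K$ we have $d(X\lambda)=y\nu\,dm$. The zero of $y$ is simple, so there are arbitrarily short arcs $I$ around $\gamma(\theta_0)$ on which $\int y\cos(\theta-\theta_0)\,dm=0$. Their ends $P,Q$ satisfy $|P-Q|\asymp|I|$ and
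$$|X(P)\lambda-X(Q)\lambda|\le C\int_I(\theta-\theta_0)^2d\sigma\le C|I|^3 .\leqno(12)$$
Thus $U_\lambda\notin C^{1,\beta}_{\rm loc}$ for $\beta>1/3$.

\smallskip
$(ii)$. The claim is symmetric in $q,q'$, so we may take for $K$ the unit ball of $\ell^q$. In the first quadrant write
$$\gamma=\big((1-t)^{1/q},t^{1/q}\big),\qquad\nu/h=\big((1-t)^{1/q'},t^{1/q'}\big),\qquad T=t(1-t).$$
Then $h\,dS=q^{-1}T^{-1/q'}dt$ and $h^{-2}d\theta=q'^{-1}T^{-1/q}dt$. Equation (2) becomes
$$\big(T^{1/q}f_t\big)_t+\frac{k}{qq'}\,T^{-1/q'}f=0 .$$
It is solved by $f=1-2t$ with $k=2q'$, and by $f=T^{1/q'}$ with $k=2q$. Extend the first function evenly and the second oddly across the axes. Both $f$ and $h^2f'$ are then continuous, so we obtain two independent eigenfunctions, each with two zeros per period.

The eigenvalue $k$ of such a function is the first Dirichlet eigenvalue of both its nodal intervals. It is thus the minimum of the quotient under two linear constraints, and $k\le k_2$ by the max-min principle. Since $k_2<k_3$, we conclude that $k_2=2\max(q,q')$.

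Finally, on short arcs the normal angle satisfies $|\theta(\sigma)-\theta(\tilde\sigma)|\ge c|\sigma-\tilde\sigma|^{\max(1,q-1)}$. So $V(I)\ge c|I|^{\max(3,2q-1)}$, and this exponent is at most $k_2-1$. Hence (10) holds with $1/\alpha=k_2-1$, and $U_{(0,1)}$ shows that $\alpha$ cannot be increased. \hfill$\square$

\medskip
{\em Remark 4.1.} Approximating the $\ell^q$ ball with large $q$ as in Lemma 3.2, we get smooth bodies of positive curvature with arbitrarily large $k_2$, hence with arbitrarily small $\alpha$. For $h=1+\varepsilon\cos4\theta$ the double eigenvalue $4$ of the disc splits. The quotients of $\cos2\theta$ and $\sin2\theta$ are $4\pm24\varepsilon+O(\varepsilon^2)$, and first order perturbation theory for even and odd functions separately gives $k_2=4+24|\varepsilon|+O(\varepsilon^2)$. So $C^{1,1/3}$ regularity fails for all small $\varepsilon\ne0$.

\medskip
{\em Remark 4.2.} The argument leading to (12) works at any point of $\partial K$ where the monotone function $\theta(\sigma)$ is differentiable. So no norm gives an exponent above $1/3$. If $\partial K$ is strictly convex but flat to infinite order at some point, the same argument gives an absolute minimizer which lies in no $C^{1,\beta}_{\rm loc}$, $\beta>0$.

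\medskip
{\em Remark 4.3.} An absolute minimizer on $\R^2$ with $u(x)=o(|x|^{1+1/\mu_2})$ at infinity is affine. Indeed, put $L=1+R^{-1}\osc_{B_{2R}}u$ and apply Theorem 4.1 to $u(Rx)/(RL)$. By (7),
$$\rho(Du(x),Du(\tilde x))\le CL^{\mu_2}|x-\tilde x|/R,$$
and the right side tends to $0$ as $R\to\infty$. The example $U_{(0,1)}$ shows that the growth rate is sharp.

\bigskip\bigskip
\centerline{\bf REFERENCES}
\bigskip

\noindent [A1] G. Aronsson; {\it Extension of functions satisfying Lipschitz conditions}, Ark. Mat. 6 (1967), 551--561.

\medskip
\noindent [A2] G. Aronsson; {\it On certain singular solutions of the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$}, Manuscripta Math. 47 (1984), 133--151.

\medskip
\noindent [ACJ] G. Aronsson, M. G. Crandall, P. Juutinen; {\it A tour of the theory of absolutely minimizing functions}, Bull. Amer. Math. Soc. 41 (2004), 439--505.

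\medskip
\noindent [AIM] K. Astala, T. Iwaniec, G. Martin; {\it Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton Univ. Press, 2009.

\medskip
\noindent [AS] S. N. Armstrong, C. K. Smart; {\it An easy proof of Jensen's theorem on the uniqueness of infinity harmonic functions}, Calc. Var. PDE 37 (2010), 381--384.

\medskip
\noindent [BI] B. Bojarski, T. Iwaniec; {\it $p$-harmonic equation and quasiregular mappings}, Banach Center Publ. 19 (1987), 25--38.

\medskip
\noindent [Br] K. K. Brustad; {\it Infinity-harmonic functions in the plane: regularity by injectivity}, arXiv:2606.08257.

\medskip
\noindent [ES] L. C. Evans, O. Savin; {\it $C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions}, Calc. Var. PDE 32 (2008), 325--347.

\medskip
\noindent [FO] R. Finn, R. Osserman; {\it On the Gauss curvature of non-parametric minimal surfaces}, J. Analyse Math. 12 (1964), 351--364.

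\medskip
\noindent [FWZ] P. Fa, C. Wang, Y. Zhou; {\it Regularity of absolute minimizers for continuous convex Hamiltonians}, J. Differential Equations 274 (2021), 1115--1164.

\medskip
\noindent [G] E. Giusti; {\it Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\medskip
\noindent [IM] T. Iwaniec, J. J. Manfredi; {\it Regularity of $p$-harmonic functions on the plane}, Rev. Mat. Iberoamericana 5 (1989), 1--19.

\medskip
\noindent [J] R. Jensen; {\it Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient}, Arch. Rat. Mech. Anal. 123 (1993), 51--74.

\medskip
\noindent [KM] A. V. Kolesnikov, E. Milman; {\it Local $L^p$-Brunn--Minkowski inequalities for $p<1$}, Mem. Amer. Math. Soc. 277 (2022), no. 1360.

\medskip
\noindent [NV] N. Nadirashvili, S. Vl\u adu\c t; {\it Singular solution to special Lagrangian equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 1179--1188.

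\medskip
\noindent [O] OpenAI; {\it Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions}, preprint, 2026, github.com/openai/math.

\medskip
\noindent [S] O. Savin; {\it $C^1$ regularity for infinity harmonic functions in two dimensions}, Arch. Rat. Mech. Anal. 176 (2005), 351--361.

\medskip
\noindent [T] P. Tolksdorf; {\it Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984), 126--150.

\medskip
\noindent [WY] C. Wang, Y. Yu; {\it $C^1$-regularity of the Aronsson equation in $\R^2$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008), 659--678.

\medskip
\noindent [X] K. Xu; {\it Infinity-harmonic functions and inverse mean curvature flow clusters}, arXiv:2607.06698.
\end{document}
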